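\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{emf}[thm]{}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\title{Configuration spaces classify three-dimensional lens spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Longoni and Salvatore discovered that the homotopy equivalent lens spaces $L(7,1)$ and $L(7,2)$ have configuration spaces of different homotopy types. This raised the question whether configuration spaces distinguish all lens spaces.

We give an explicit formula for the rational Whitehead products, up to degree four, of the space of pairs of distinct points of $L(p,q)$. We show that these products determine $L(p,q)$ up to homeomorphism. It follows that for every $n\geq 2$ the homotopy type of the ordered, or of the unordered, configuration space of $n$ points is a complete invariant of lens spaces. For two ordered points it is a complete invariant of closed orientable prime $3$-manifolds.
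\end{abstract}

\maketitle

\section{Main Results}

\subsection{Introduction}

Manifolds are smooth, and lens spaces are three-dimensional. The {\em configuration space\/} $F_n(M)$ consists of the ordered $n$-tuples of distinct points of $M$, and $B_n(M)=F_n(M)/S_n$ is its unordered version. Homeomorphisms are not required to preserve orientation. Thus $L(p,q)$ and $L(p,q')$ are homeomorphic exactly when $q'\equiv\pm q^{\pm1}\pmod p$.

For closed $M$, the loop space of $F_n(M)$ and its high suspensions depend only on the homotopy type of $M$, by Levitt~\cite{Levitt} and Aouina and Klein~\cite{AK}. The space $F_n(M)$ itself was long conjectured to have the same property. Longoni and Salvatore~\cite{LS} disproved this: the universal cover of $F_2(L(7,2))$ has a nonzero Massey product, and that of $F_2(L(7,1))$ has none.

Their example leads to the following question, which is the subject of the paper~\cite{ES} of Evans-Lee and Saveliev: {\em if $F_2(L)$ and $F_2(L')$ are homotopy equivalent, must the lens spaces $L$ and $L'$ be homeomorphic?\/} Miller~\cite{Miller} computed the Massey products and rational models of the universal covers for all lens spaces, and~\cite{ES} obtained restrictions on $L,L'$ from Massey products and Cheeger--Simons characters. Naef~\cite{Naef} and Naef and Safronov~\cite{NS} related Whitehead torsion to the string coproduct. That operation uses the embedding of the diagonal in $M\times M$, which an arbitrary homotopy equivalence of configuration spaces need not respect. We know of no earlier answer to the question.

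In this paper we answer it affirmatively. In fact $L$ is determined by the rational groups $\pi_2,\pi_3,\pi_4$ of $F_2(L)$ and their Whitehead products, without the action of the fundamental group. We then treat any number of points, ordered or not, and other $3$-manifolds.

The method resembles Chernov's construction~\cite{Chernov} of the universal order one invariant of framed knots in $S^1$-bundles. He pulls one branch of a knot along the fiber until it collides with another branch, records the collisions with their homotopy classes, and proves that this record loses no order one information. The classes of crossing changes correspond to the small spheres that link the diagonal in $M\times M$. We work with such spheres and pull a whole copy of $M$ along the fibers of its Seifert fibrations. The collisions then give a quadratic expression in the linking spheres, and again we prove that nothing is lost. Submanifolds swept out by such rotations also underlie the Massey product calculations of~\cite{LS,Miller}. The main new step is to recognize the linking spheres from the Whitehead products alone, see Proposition~\ref{spheres}.

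\subsection{Construction of the invariant}

\begin{defin}\label{defW}
The {\em Whitehead algebra\/} $W(X)$ of a connected space $X$ is $(\pi_2\oplus\pi_3\oplus\pi_4)(X)\otimes\Q$, with the Whitehead products $\pi_2\times\pi_2\to\pi_3$ and $\pi_3\times\pi_2\to\pi_4$. Write $W_k$ for its summand of degree $k$, and $[W_2,W_2]\subset W_3$ for the span of the products. Put
\[
\cZ(X)=\{e\in W_2 : [\tau,e]=0 \text{ for some } \tau\in W_3\setminus[W_2,W_2]\}.
\]
\end{defin}

The algebra $W(X)$ does not change when $X$ is replaced by its universal cover. Every isomorphism of Whitehead algebras preserves $\cZ$.

\begin{emf}{\bf Grids.}\label{grids}
The torus $T=(\R/\Z)^2$ acts on $S^3\subset\C^2$ by
\[
(s,t)\cdot(z_1,z_2)=(e^{2\pi is}z_1,\,e^{2\pi it}z_2).
\]
A {\em grid\/} is a finite nonempty set $\Gamma\subset T$ whose points have pairwise distinct first coordinates and pairwise distinct second coordinates. Projection to the two factors places $\Gamma$ on two oriented circles, which we call the {\em first\/} and the {\em second circle\/}. The graphs $\Delta_g=\{(x,gx)\}$, $g\in\Gamma$, are pairwise disjoint. Put
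\[
X_\Gamma=(S^3\times S^3)\setminus\bigcup_{g\in\Gamma}\Delta_g .
\]
The lens space $L(p,q)$ is the quotient of $S^3$ by the group $\Gamma_{p,q}=\{(k/p,kq/p):k\in\Z/p\}$. This group is a grid, and $X_{\Gamma_{p,q}}$ is the universal cover of $F_2(L(p,q))$.
\end{emf}

\begin{emf}{\bf The homotopy groups of $X_\Gamma$.}\label{groups}
The first projection $X_\Gamma\to S^3$ is a bundle with fiber $S^3\setminus\Gamma x$, which is homotopy equivalent to a wedge of $|\Gamma|-1$ two-spheres. Call $u\in T\setminus\Gamma$ {\em admissible\/} if $\Gamma\cup\{u\}$ is a grid. An admissible $u$ gives a section
\[
\sigma_u(x)=(x,ux).
\]
Hence $X_\Gamma$ is simply connected, and its homotopy groups are the sums of those of the fiber and of $S^3$.

Let $e_g$ be the {\em linking sphere\/} of $\Delta_g$, i.e.\ the oriented boundary of a small ball around $gx$ in a fiber. Let $H=H_\Gamma$ be the rational vector space generated by the $e_g$ subject to the single relation $\sum e_g=0$. Regard $S^3$ as the group of unit quaternions $z_1+z_2j$, and let $\eta(x)=xix^{-1}$ be the Hopf map. Hilton's theorem~\cite{Hilton} on wedges of spheres gives
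\begin{equation}\label{Hilton}
W_2=H,\qquad W_3=\Q\sigma_u\oplus\Sym^2H,\qquad
W_4=(\Sym^2H\otimes H)/\langle a^2\otimes a\rangle .
\end{equation}
Here $a^2\in\Sym^2H$ stands for $a\circ\eta$, the subspace $\Sym^2H$ is $[W_2,W_2]$, and $k\otimes a$ stands for $[k,a]$. The tensors $a^2\otimes a$ span the subspace of totally symmetric tensors. In particular,
\begin{equation}\label{dependent}
[a^2,b]=0\quad\text{if and only if $a$ and $b$ are linearly dependent.}
\end{equation}

For nonempty $\Gamma'\subset\Gamma$, the inclusion $X_\Gamma\subset X_{\Gamma'}$ induces a surjection of Whitehead algebras. By~\eqref{Hilton}, its kernel is the ideal generated by the $e_g$ with $g\notin\Gamma'$.
\end{emf}

The only products not yet described are those with $\sigma_u$. As $u$ is pulled along one of the circle factors of $T$, the class $\sigma_u$ can change only when the section collides with some $\Delta_g$. The following correction term keeps track of the collisions.

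\begin{defin}\label{defQ}
For three distinct points $x,y,z$ of a grid, put $O(x,y,z)=1$ if they have the same cyclic order on the two circles, and $O(x,y,z)=-1$ otherwise. The function $O$ is symmetric. For $u$ admissible or $u\in\Gamma$, put
\[
Q_u=\sum O(u,x,y)\,e_xe_y\in\Sym^2H,
\]
where the sum is over the ordered pairs of distinct points $x,y\in\Gamma\setminus\{u\}$.
\end{defin}

\begin{thm}\label{formula}
Let $\Gamma$ be a grid. Then
\begin{description}
\item[1] the class $\sigma=\sigma_u-\frac14Q_u\in W_3(X_\Gamma)$ is the same for all admissible $u$;
\item[2] $[\sigma,e_g]=-\frac14[Q_g,e_g]$ for every $g\in\Gamma$.
\end{description}
\end{thm}

Theorem~\ref{formula} is proved in Section~\ref{proofformula}. The next statement shows that, in general, the algebra remembers its generators.

\begin{prop}\label{spheres}
Let $\Gamma=\Gamma_{p,q}$. If $q\equiv\pm1\pmod p$, then $\cZ(X_\Gamma)=H$. Otherwise $\cZ(X_\Gamma)$ is the union of the $p$ lines $\Q e_g$, $g\in\Gamma$.
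\end{prop}

Proposition~\ref{spheres} is proved in Section~\ref{proofspheres}. It leads to our main result.

\begin{thm}\label{main}
For lens spaces $L$ and $L'$ the following are equivalent:
\begin{description}
\item[1] $L$ and $L'$ are homeomorphic;
\item[2] $F_2(L)$ and $F_2(L')$ are homotopy equivalent;
\item[3] the universal covers of $F_2(L)$ and $F_2(L')$ are rationally homotopy equivalent;
\item[4] $W(F_2(L))$ and $W(F_2(L'))$ are isomorphic.
\end{description}
\end{thm}

Theorem~\ref{main} is proved in Section~\ref{proofmain}.

\begin{thm}\label{many}
Let $L,L'$ be lens spaces and let $n\geq2$. If $F_n(L)\simeq F_n(L')$, or if $B_n(L)\simeq B_n(L')$, then $L$ and $L'$ are homeomorphic.
\end{thm}

Theorem~\ref{many} is proved in Section~\ref{proofmany}.

\begin{thm}\label{general}
Let $M,M'$ be closed connected orientable $3$-manifolds with $F_2(M)\simeq F_2(M')$.
\begin{description}
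\item[1] If $M$ and $M'$ are prime, then they are homeomorphic.
\item[2] If $M$ and $M'$ are rational homology spheres, then their prime summands can be matched in homeomorphic pairs.
\end{description}
\end{thm}

Theorem~\ref{general} is proved in Section~\ref{proofgeneral}.

\begin{rem}
Statement 2 of Theorem~\ref{general} says nothing about the relative orientations of the summands. We do not decide whether $F_2$ classifies all connected sums.
\end{rem}

\section{Proofs}

\subsection{Proof of Theorem~\ref{formula}}\label{proofformula}

To prove the first statement we must show that for admissible $u,u'$
\begin{equation}\label{difference}
\sigma_u-\sigma_{u'}=\tfrac14(Q_u-Q_{u'}).
\end{equation}
Both sides lie in $\Sym^2H$, and both are natural under passing to a subset $\Gamma'\subset\Gamma$. An element of $\Sym^2H$ is a quadratic form on the space $H^*$ of functions $\Gamma\to\Q$ with sum zero. Fix $o\in\Gamma$. The functions $\delta_x-\delta_o$, $x\neq o$, are a basis of $H^*$, and the sum of two of them is supported on at most three points. So a quadratic form vanishes if it vanishes on all functions supported on at most three points. It therefore suffices to prove~\eqref{difference} for $|\Gamma|\leq3$.

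In that case the two cyclic orders of $\Gamma$ are equal or opposite. The reflection $c(z_1,z_2)=(z_1,\bar z_2)$ gives a homeomorphism $c\times c:X_\Gamma\to X_{\bar\Gamma}$, where the bar on $T$ denotes $(s,t)\mapsto(s,-t)$. It sends $e_g$ to $-e_{\bar g}$ and $\sigma_u$ to $-\sigma_{\bar u}$, and the bar changes the sign of $O$. Hence~\eqref{difference} holds for $\Gamma$ if it holds for $\bar\Gamma$, and we may assume that the two orders are equal.

An isotopy of the second circle now moves $\Gamma$ into the diagonal $\{s=t\}$ of $T$, carrying $u$ and $u'$ along. The graphs $\Delta_g$ stay disjoint from each other and from the two sections, and $O$ does not change. By isotopy extension we may assume that each $g\in\Gamma$ has the form $(s_g,s_g)$.

Then $g$ acts on the quaternions by left multiplication by $e^{2\pi is_g}$, i.e.\ along the fibers of a Hopf fibration. The map $(x,y)\mapsto(x,yx^{-1})$ identifies $X_\Gamma$ with
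\[
S^3\times\bigl(S^3\setminus\{e^{2\pi is_g}:g\in\Gamma\}\bigr).
\]
Let $\sigma_*$ be the class of $S^3\times\{\text{point}\}$. Write $u=(s,t)$ with real $t\leq s<t+1$, and put $\alpha=\pi(s+t)$, $\beta=\pi(s-t)$. Then $ux=e^{i\alpha}xe^{i\beta}$, so the second component of $\sigma_u$ is
\[
x\longmapsto e^{i\alpha}\bigl(\cos\beta+\eta(x)\sin\beta\bigr).
\]
This is the Hopf map followed by a parametrization of the boundary of the ball of radius $\beta$ centered at $e^{i\alpha}$. (For $\beta=0$ it is constant.) The ball meets the fiber $\{e^{i\theta}\}$ in the arc $2\pi t\leq\theta\leq2\pi s$. Let $A\subset\Gamma$ be the set of points that one meets when pulling along the fiber from $e^{2\pi it}$ to $e^{2\pi is}$, and put $e_A=\sum_{g\in A}e_g$. The boundary of the ball represents $\pm e_A$, so
\[
\sigma_u=\sigma_*+e_A^2 .
\]

On the other hand, $O(u,x,y)=-1$ precisely when exactly one of $x,y$ lies in $A$. Since $e_{\Gamma\setminus A}=-e_A$, we get
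\[
Q_u=(e_{\Gamma\setminus A}-e_A)^2-\sum_{x\in\Gamma}e_x^2=4e_A^2-\sum_{x\in\Gamma}e_x^2 .
\]
Thus $\sigma_u-\frac14Q_u=\sigma_*+\frac14\sum e_x^2$ does not depend on $u$. This proves~\eqref{difference}.

For the second statement let $\Gamma$ be arbitrary. For small $\varepsilon$ the set
\[
U=\{(x,y):0<\operatorname{dist}(y,gx)<\varepsilon\}
\]
lies in $X_\Gamma$ and is homotopy equivalent to $S^3\times S^2$. Take $u=g+(\delta,\delta)$ with $\delta>0$ very small. Both $\sigma_u$ and $e_g$ are represented in $U$. Since $\pi_4(U)$ is finite, $[\sigma_u,e_g]=0$ in $W_4$.

For distinct $x,y\in\Gamma\setminus\{g\}$ we have $O(u,x,y)=O(g,x,y)$ and $O(u,g,y)=1$. Therefore
\[
Q_u=Q_g+2e_g\sum_{y\neq g}e_y=Q_g-2e_g^2 .
\]
Since $[e_g^2,e_g]=0$, we obtain $[\sigma,e_g]=-\frac14[Q_u,e_g]=-\frac14[Q_g,e_g]$. \qed

\subsection{Proof of Proposition~\ref{spheres}}\label{proofspheres}

We first compute $\cZ$ for grids of four points, and then show that $\Gamma_{p,q}$ contains enough nontrivial quadruples.

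Let $x,y,z,w$ be distinct points of a grid. Call the chords $xy$ and $zw$ {\em discordant\/} if they cross on exactly one of the two circles. The triples $(x,y,z)$ and $(x,y,w)$ have opposite cyclic orders on a circle exactly when these chords cross there. Hence
\begin{equation}\label{discordant}
xy\text{ and }zw\text{ are discordant}\iff O(x,y,z)\neq O(x,y,w).
\end{equation}

Four points can be divided into two pairs in three ways. On each circle exactly one of the three divisions gives crossing chords. If it is the same division on both circles, we call the quadruple {\em flat\/}. By~\eqref{discordant}, $O$ is then constant on its triples. Otherwise we call the quadruple {\em twisted\/}. In this case two of the divisions give discordant chords, and we call the remaining one the {\em free division\/}.

\begin{prop}\label{four}
Let $\Gamma$ be a grid.
\begin{description}
\item[a] If $O$ is constant on the triples of $\Gamma$, then $\cZ(X_\Gamma)=H$.
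\item[b] If $\Gamma=\{1,2,3,4\}$ is a twisted quadruple with free division $12|34$, then
\[
\cZ(X_\Gamma)=\Bigl\{\sum c_ie_i:\ c_1=c_2\ \text{ or }\ c_3=c_4\Bigr\}.
\]
\end{description}
\end{prop}

\begin{proof}
(a) If $O=\pm1$ identically, then $Q_g=\pm(2e_g^2-\sum_xe_x^2)$. By Theorem~\ref{formula}, the class $\sigma\mp\frac14\sum_x e_x^2$ has zero product with every $e_g$.

(b) By~\eqref{discordant}, after interchanging the pairs $12$ and $34$ if necessary,
\[
O(1,2,3)=O(1,2,4)=1,\qquad O(1,3,4)=O(2,3,4)=-1 .
\]
Put $f=e_1+e_2=-e_3-e_4$ and $b=e_1e_2-e_3e_4$. Expanding the definition of $Q_i$ gives
\[
\tfrac12Q_i=b-f^2+e_i^2\quad(i=1,2),\qquad
\tfrac12Q_i=b+f^2-e_i^2\quad(i=3,4).
\]
So the class $\tau=\sigma+\frac12(b-f^2)$ satisfies
\[
[\tau,e_1]=[\tau,e_2]=0,\qquad [\tau,e_i]=-[f^2,e_i]\quad(i=3,4).
\]
Since $[f^2,e_3+e_4]=0$, for $e=\sum c_ie_i$ we have
\[
[\tau,e]=(c_4-c_3)[f^2,e_3].
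\]
If $c_3=c_4$, then $[\tau,e]=0$. If $c_1=c_2$, then $e$ lies in the span of $e_3,e_4$, and $[\tau+f^2,e]=0$. In both cases $e\in\cZ$.

Conversely, let $e\in\cZ$ and $c_3\neq c_4$. Then $[\tau+k,e]=0$ for some $k\in\Sym^2H$, so $[f^2,e_3]$ is a multiple of $[k,e]$. The description of $W_4$ in~\eqref{Hilton} is functorial in $H$, and the projection $H\to H/\Q e$ kills $[k,e]$. By~\eqref{dependent}, the images of $f$ and $e_3$ in $H/\Q e$ are dependent. But $f$ and $e_3$ are independent in $H$. Hence $e$ lies in their span, which is the span of $e_3,e_4$. This means that $c_1=c_2$.
\end{proof}

\begin{prop}\label{partition}
Let $\Gamma=\Gamma_{p,q}$ with $q\not\equiv\pm1\pmod p$, and let $\Gamma=A\sqcup B$ with $|A|,|B|\geq2$. Then there are $a,a'\in A$ and $b,b'\in B$ such that the chords $aa'$ and $bb'$ are discordant.
\end{prop}

\begin{proof}
Note that $p\geq5$. We first show that
\begin{itemize}
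\item[$(*)$] no set $I\subset\Gamma$ with $2\leq|I|\leq p-2$ is an interval of consecutive points on both circles.
\end{itemize}
Identify $\Gamma$ with $\Z/p$. The step to the next point is $+1$ on the first circle and $+r$ on the second, where $rq\equiv1$ and $2\leq r\leq p-2$. If $I$ is an interval on the first circle, then $(I+r)\setminus I$ has $\min(|I|,p-|I|,r,p-r)\geq2$ elements. If $I$ were an interval on the second circle, this set would have one element. This proves $(*)$.

Suppose now that the Proposition fails. Then a chord of $A$ and a chord of $B$ cross on the first circle if and only if they cross on the second. Two points of $A$ lie in the same maximal interval of points of $A$ exactly when their chord crosses no chord of $B$. So these maximal intervals are the same sets on the two circles, and by $(*)$ they are single points. The same holds for $B$. Thus the points of $A$ and $B$ alternate on both circles.

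Let $a,a'$ be the neighbors of some $b\in B$ on the first circle. The chord $aa'$ crosses all the chords $bb'$, $b'\in B\setminus\{b\}$. So on the second circle, too, $b$ is the only point of $B$ on its side of $aa'$. By alternation, $a$ and $a'$ are the neighbors of $b$ on the second circle. Then $\{a,b\}$ contradicts $(*)$.
\end{proof}

\begin{emf}
We can now prove Proposition~\ref{spheres}. If $q\equiv\pm1$, then $O$ is constant and Proposition~\ref{four}.a applies. Let $q\not\equiv\pm1$. By Theorem~\ref{formula} we have $[\sigma+\frac14Q_g,e_g]=0$, so $\Q e_g\subset\cZ$.

Take $e=\sum c_xe_x$ that lies on none of these lines. Then every level set of the function $c$ has at most $p-2$ points. Let $A$ be a level set with at least two points if there is one, and any set of two points otherwise. Put $B=\Gamma\setminus A$. Then $|A|,|B|\geq2$, and $c_a\neq c_b$ for all $a\in A$, $b\in B$.

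Proposition~\ref{partition} gives a twisted quadruple $\Gamma'=\{a,a',b,b'\}$ whose free division is not $aa'|bb'$. Each pair of the free division thus consists of a point of $A$ and a point of $B$. By Proposition~\ref{four}.b, the image of $e$ is not in $\cZ(X_{\Gamma'})$. The map $W(X_\Gamma)\to W(X_{\Gamma'})$ preserves the coefficient of $\sigma_u$, so it sends $\cZ(X_\Gamma)$ into $\cZ(X_{\Gamma'})$. Hence $e\notin\cZ(X_\Gamma)$. \qed
\end{emf}

\subsection{Proof of Theorem~\ref{main}}\label{proofmain}

The implications $1\Rightarrow2\Rightarrow3\Rightarrow4$ are clear. For $4\Rightarrow1$ we need a classical fact about graphs. A {\em module\/} of a graph is a set $A$ of vertices such that each vertex outside $A$ is joined either to all of $A$ or to none of $A$. A graph with at least four vertices is {\em prime\/} if its only modules are the empty set, the single vertices and the set of all vertices. The complement of a prime graph is prime. An orientation of the edges is {\em transitive\/} if $x\to y\to z$ implies $x\to z$.

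\begin{prop}[Gallai~\cite{Gallai}; see also {\cite[Chapter 5]{Golumbic}}]\label{Gallai}
Any two transitive orientations of a prime graph are either equal or reverse to each other.
\end{prop}

Let $\Gamma=\Gamma_{p,q}$ and $\Gamma'=\Gamma_{p',q'}$, and let $\Phi:W(X_\Gamma)\to W(X_{\Gamma'})$ be an isomorphism. Comparing the dimensions of $W_2$ gives $p=p'$. A rational vector space of dimension at least two is not a finite union of lines. So by Proposition~\ref{spheres}, $q\equiv\pm1$ if and only if $q'\equiv\pm1$, and then the lens spaces are homeomorphic. From now on $q,q'\not\equiv\pm1$.

\medskip
{\em Step 1: recovering the linking spheres.\/} By Proposition~\ref{spheres} there are a bijection $\phi:\Gamma\to\Gamma'$ and nonzero rationals $\lambda_g$ with $\Phi(e_g)=\lambda_ge'_{\phi(g)}$. Up to a factor, the only linear relation among the linking spheres is that their sum is zero. Hence all the $\lambda_g$ are equal. We identify the sets $\Gamma$ and $\Gamma'$ by $\phi$, and write $O$ and $O'$ for their sign functions.

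\medskip
{\em Step 2: recovering $O$ up to sign.\/} Fix four points. By~\ref{groups}, $\Phi$ induces an isomorphism between the Whitehead algebras of the corresponding quadruples in $\Gamma$ and $\Gamma'$. It multiplies the four linking spheres by a common scalar, and it preserves $\cZ$. By Proposition~\ref{four}, the two quadruples are both flat, or both twisted with the same free division. So $\Gamma$ and $\Gamma'$ have the same discordant pairs of chords.

By~\eqref{discordant}, the product $OO'$ does not change when one point of a triple is replaced by another. Hence it is constant. Replacing $q'$ by $-q'$ reverses the second circle of $\Gamma'$ and changes the sign of $O'$, so we may assume that $O'=O$.

\medskip
{\em Step 3: recovering the two circles.\/} Fix $o\in\Gamma$, and cut the circles at $o$. This gives linear orders $<_1,<_2$ on $\Gamma\setminus\{o\}$ for the first grid, and $<_1',<_2'$ for the second. Let $\mathcal G$ be the graph on $\Gamma\setminus\{o\}$ in which $x,y$ are joined when $O(o,x,y)=-1$. Its edges are the pairs on which $<_1$ and $<_2$ disagree. They are also the pairs on which $<_1'$ and $<_2'$ disagree.

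We claim that $\mathcal G$ is prime. Suppose that $A$ is a module with $2\leq|A|\leq p-2$, and put $B=\Gamma\setminus A$. For distinct $a,a'\in A$ and $b\in B\setminus\{o\}$ we have $O(o,b,a)=O(o,b,a')$. By~\eqref{discordant} the chords $ob$ and $aa'$ are not discordant, so $O(a,a',b)=O(a,a',o)$. Thus $O(a,a',b)$ is independent of $b\in B$, and no chord of $A$ is discordant with a chord of $B$. This contradicts Proposition~\ref{partition}.

The order $<_1$ orients both $\mathcal G$ and its complement transitively, since each of these two orientations is an intersection of two linear orders. The same is true of $<_1'$. By Proposition~\ref{Gallai}, the order $<_1'$ agrees with $<_1$ on all the edges of $\mathcal G$ or on none, and likewise on the non-edges. So $<_1'$ is one of $<_1,>_1,<_2,>_2$. The order $<_2'$ is determined by $<_1'$ and $\mathcal G$. Therefore $(<_1',<_2')$ is one of
\[
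(<_1,<_2),\qquad(>_1,>_2),\qquad(<_2,<_1),\qquad(>_2,>_1).
\]
In $\Gamma_{p,q}$, one step along the first circle is $q$ steps along the second. So $q'\equiv q$ in the first two cases, and $qq'\equiv1$ in the last two. Allowing for the sign change in Step 2, we get $q'\equiv\pm q^{\pm1}\pmod p$. \qed

\subsection{Proof of Theorem~\ref{many}}\label{proofmany}

Let $L=S^3/G$ with $G\cong\Z/p$. Let $Y_n\subset(S^3)^n$ be the set of tuples of points from pairwise distinct orbits. It is the complement of finitely many submanifolds of codimension three, so it is simply connected. Thus it is the universal cover of $F_n(L)$, with deck group $G^n$, and of $B_n(L)$, with deck group $G^n\rtimes S_n$. In both cases the order of the fundamental group determines $p$. We may assume that $p\geq3$, since otherwise $p$ determines $L$. Primes will denote the corresponding objects for $L'$.

\medskip
{\em Ordered points.\/} For $k\geq3$ the map $Y_k\to Y_{k-1}$ that forgets the last point is a bundle, and its fiber is a punctured $S^3$. It has a section, obtained by placing the new point near the first one in the direction of a nonvanishing vector field. The rational homotopy groups of the fiber are generated under Whitehead products by their part of degree two. By induction on $n$, for every pair $i<j$ the projection to the $i$th and $j$th points induces a surjection
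\[
W(Y_n)\to W(Y_2),
\]
whose kernel is the ideal generated by its part $K_{ij}$ of degree two.

We describe $K_{ij}$ in terms of the deck action. The group $\pi_2(Y_n)=H_2(Y_n)$ is spanned by the linking spheres $e^{ij}_g$ of the submanifolds $\{x_j=gx_i\}$. For fixed $i<j$, the group $G^n$ permutes these spheres through its quotient $(g_1,\dots,g_n)\mapsto g_jg_i^{-1}$. Let $C_{ij}\cong\Z/p$ be the group of characters of $G^n$ that factor through this quotient. Distinct groups $C_{ij}$ intersect trivially.

It follows that every character occurring in $\pi_2(Y_n)\otimes\C$ lies in some $C_{ij}$, and that a nontrivial character occurs at most once. The projection to the $i$th and $j$th points is equivariant and surjective on $\pi_2$. Its target $\pi_2(Y_2)\otimes\C$ is the sum of the nontrivial characters of $C_{ij}$. Hence $K_{ij}\otimes\C$ is the sum of the isotypic components of all characters outside $C_{ij}\setminus\{1\}$.

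A homotopy equivalence $F_n(L)\simeq F_n(L')$ identifies the deck groups and gives an equivariant isomorphism $W(Y_n)\cong W(Y_n')$. A generator of $C_{12}$ is a character of order $p$ that occurs in $\pi_2\otimes\C$, so it generates some $C'_{ij}$. Thus $C_{12}$ corresponds to $C'_{ij}$, and $K_{12}$ corresponds to $K'_{ij}$. Passing to the quotients gives $W(Y_2)\cong W(Y_2')$, and Theorem~\ref{main} applies.

\medskip
{\em Unordered points.\/} We show that every abelian normal subgroup $N$ of $G^n\rtimes S_n$ lies in $G^n$. Write $G^n$ additively, and let $a\in N$ have image $\theta\in S_n$. For $b\in G^n$ the commutator $(\theta-1)b$ lies in $N$, so it commutes with $a$. Thus $(\theta-1)^2b=0$. If $\theta$ moves the index $i$ and $b$ is the $i$th standard generator, then the $i$th coordinate of $\theta^2b-2\theta b+b$ is $1$ or $2$. This is nonzero since $p\geq3$. Hence $\theta=1$.

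So $G^n$ is the largest abelian normal subgroup. A homotopy equivalence $B_n(L)\simeq B_n(L')$ therefore lifts to one between $F_n(L)$ and $F_n(L')$, and the ordered case applies. \qed

\subsection{Proof of Theorem~\ref{general}}\label{proofgeneral}

Put $\pi=\pi_1(M)$ and $\pi'=\pi_1(M')$. The diagonal has codimension three, so a homotopy equivalence $F_2(M)\simeq F_2(M')$ identifies $\pi\times\pi$ with $\pi'\times\pi'$. Call this group $P$. We use the following consequence of geometrization.

\begin{prop}[see {\cite[Section 2.1]{AFW}}]\label{rigid}
Closed orientable prime $3$-manifolds with isomorphic fundamental groups are homeomorphic, unless they are lens spaces.
\end{prop}

\begin{emf}{\bf Prime manifolds.}
A closed orientable prime $3$-manifold has finite fundamental group, or is $S^1\times S^2$, or is aspherical. These cases correspond to $P$ being finite, being $\Z^2$, or being neither. So $M$ and $M'$ are of the same kind, and the second case is clear. If $P$ is finite, then $\pi\cong\pi'$ by the Krull--Schmidt theorem, and we apply Proposition~\ref{rigid} or Theorem~\ref{main}.

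Let $M$ and $M'$ be aspherical. The universal cover of $F_2(M)$ is the complement, in the contractible manifold $\widetilde M\times\widetilde M$, of the graphs of the deck transformations. By the Thom isomorphism, its second homology is freely generated by their linking spheres. So $\pi_2(F_2(M))$ is the permutation module $\Z[P/D]$, where $D\cong\pi$ is the diagonal subgroup. The same description for $M'$ shows that this module is free of rank one over the group ring of the normal subgroup $N=1\times\pi'$.

Its $N$-coinvariants are therefore $\Z$, so $N$ is transitive on $P/D$, i.e.\ $P=ND$. The group $N\cap D$ fixes a nonzero element of $\Z[N]$, so it is finite. It is then trivial, because $\pi'$ is torsion free. Thus $\pi\cong D\cong P/N\cong\pi'$, and Proposition~\ref{rigid} applies. This proves statement 1.
\end{emf}

For connected sums we isolate one lens space summand by means of a finite cover.

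\begin{prop}\label{summand}
Let $M=L\#N$, where $L=S^3/\Gamma$ with $\Gamma=\Gamma_{p,q}$, and $N$ is a rational homology sphere. Let $K$ be the kernel of the projection $\pi\to\Gamma$. Then the cover of $F_2(M)$ corresponding to $K\times K$ is joined to $X_\Gamma$ by maps that are isomorphisms on rational cohomology.
\end{prop}

\begin{proof}
Let $N^\circ\subset M$ be $N$ with an open ball removed. It is rationally acyclic. The cover $\widehat M$ of $M$ corresponding to $K$ is a rational homology sphere containing $p$ copies $N_1,\dots,N_p$ of $N^\circ$. Collapsing each of them to a point gives an equivariant map $\kappa:\widehat M\to S^3$.

The cover of $F_2(M)$ in question is $\widehat M^2\setminus E$, where $E$ is the union of the graphs of the deck transformations. Put
\[
E^+=(\kappa\times\kappa)^{-1}\Bigl(\bigcup_g\Delta_g\Bigr)=E\cup\bigcup_{i,j}N_i\times N_j .
\]
Each $N_i\times N_j$ meets $E$ in a copy of $N^\circ$. Hence $E\subset E^+$ is a rational homology equivalence. By duality in $\widehat M^2$, so is the inclusion $\widehat M^2\setminus E^+\subset\widehat M^2\setminus E$.

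The map $\kappa\times\kappa:\widehat M^2\setminus E^+\to X_\Gamma$ is proper and surjective, and its fibers are points or copies of $N^\circ$. By the Vietoris--Begle theorem it is an isomorphism on rational cohomology.
\end{proof}

\begin{emf}{\bf Rational homology spheres.}
By statement 1 we may assume that $M$ is not prime. Then $\pi$ is a nontrivial free product, so it has trivial center and is not a nontrivial direct product. If a group with trivial center has two decompositions $A\times B=A'\times B'$, then $A=(A\cap A')\times(A\cap B')$, and similarly for $B$. Hence the two decompositions of $P$ have the same factors. After interchanging the two points of $F_2(M')$ if necessary, the equivalence induces $\varphi_1\times\varphi_2$ for isomorphisms $\varphi_1,\varphi_2:\pi\to\pi'$.

There are no summands $S^1\times S^2$. So by the Kurosh theorem each $\varphi_i$ maps the groups of the prime summands of $M$ to conjugates of the groups of the prime summands of $M'$, and gives a bijection between the summands. We use the bijection given by $\varphi_1$. By Proposition~\ref{rigid} it remains to consider a lens space summand $L=S^3/\Gamma$ of $M$, with $|\Gamma|=p\geq2$.

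Let $K$ be as in Proposition~\ref{summand}, and let $L_i'$ be the summand of $M'$ that $\varphi_i$ assigns to $L$. The subgroup $K$ is normally generated by the other free factors. So $K_i'=\varphi_i(K)$ is the kernel of $\pi'\to\pi_1(L_i')$. The covers $\widehat X$ of $F_2(M)$ and $\widehat X'$ of $F_2(M')$ corresponding to $K\times K$ and $K_1'\times K_2'$ are homotopy equivalent. By Proposition~\ref{summand}, $H^2(\widehat X;\Q)$ has dimension $p-1>0$.

The space $\widehat X'$ is obtained from a product $V$ of two rational homology spheres by removing the preimage $E$ of the diagonal of $M'\times M'$. Suppose that $L_1'$ and $L_2'$ were different summands. Then $\pi'\to\pi_1(L_1')\times\pi_1(L_2')$ would be onto, so $E$ would be a connected finite cover of $M'$. Rationally, $H_4(V)=0$ and $H_3(E)\to H_3(V)$ would be injective. This would give $H^2(\widehat X';\Q)\cong H_4(V,E;\Q)=0$, a contradiction.

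So $L_1'$ and $L_2'$ are the same summand $L'=S^3/\Gamma'$. Applying Proposition~\ref{summand} to both manifolds, we see that $X_\Gamma$ and $X_{\Gamma'}$ have isomorphic Sullivan minimal models. These spaces are simply connected and of finite type, so they are rationally homotopy equivalent~\cite{FHT}. By Theorem~\ref{main}, $L$ and $L'$ are homeomorphic. This proves statement 2. \qed
\end{emf}

\end{document}
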